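# The Green–Griffiths–Lang conjecture for irregular surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Green–Griffiths–Lang conjecture for every complex surface of log general type with nonzero first Betti number. The new case is irregularity one. In that case we also obtain Kobayashi hyperbolicity modulo a curve and a linear bound for the degree of a curve in terms of its Euler characteristic. The results apply to the complement of every reducible normal crossing plane curve of degree at least four.

## 1. Introduction

The Green–Griffiths–Lang conjecture predicts that a variety of log general type has a proper Zariski closed subset containing all its nonconstant entire curves.

**Theorem 1.** Let $U$ be a smooth complex quasi-projective surface of log general type, possibly projective. Suppose there is a nonconstant morphism $\pi:U\to B$, where $B$ is an elliptic curve or $\mathbb C^*$. Fix a projective compactification $X$ of $U$. There is a proper Zariski closed set $Z\subset U$ with the following properties.

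**(a)** For every compact $Q\subset U\setminus Z$, the derivatives $f'(0)$ of holomorphic maps $f:\mathbb D\to U$ with $f(0)\in Q$ are bounded. Hence $U$ is Kobayashi hyperbolic modulo $Z$, and every nonconstant entire curve in $U$ lies in $Z$.

**(b)** There is a constant $A_U$ such that
$$\deg f^*\mathcal O_X(1)\le A_U\,(2g(\mathcal C)-2+\#S)$$
for every smooth projective curve $\mathcal C$, finite set $S\subset\mathcal C$, and nonconstant morphism $f:\mathcal C\setminus S\to U$ with image not in $Z$.

**(c)** Every holomorphic map $\mathbb D\setminus\{0\}\to U$ with image not in $Z$ extends to a holomorphic map $\mathbb D\to X$.

**Corollary 2.** The Green–Griffiths–Lang conjecture holds for every smooth surface of log general type that has a finite étale cover with $b_1>0$. In particular it holds for every projective surface of general type with $q>0$, and such a surface contains only finitely many rational and elliptic curves.

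**Corollary 3.** Statements (a)–(c) hold for the complement in $\mathbb P^2$ of every reducible normal crossing curve of degree at least $4$. Examples are a line and a cubic, or two conics.

The set $Z$ and the constant $A_U$ are not effective.

### Previous results

For projective surfaces the conjecture was known when $c_1^2>c_2$, by Bogomolov and McQuillan [Bo, McQ]. It was also known when $q\ge2$, by work of Bloch, Ochiai, Kawamata, Noguchi–Winkelmann–Yamanoi, Lu and Yamanoi [NWY, Lu, Ya]. See [ANY] for a recent account. Cadorel–Deng–Yamanoi [CDY] proved it for quasi-projective varieties with a generically finite map to a semi-abelian variety. For $q=1$, even the finiteness of elliptic curves was, to my knowledge, open.

For plane curves with three components, see [NWY] for entire curves and Corvaja–Zannier [CZ1, CZ2] for (b). For two components, the known results need either the logarithmic inequality $\bar c_1^2>\bar c_2$ [EG] or a genericity assumption. Hou–Wang–Xie [HWX], improving on Rousseau [Ro], treat entire curves for general pairs of degrees $(\ge3,\ge3)$, $(2,\ge5)$ and $(1,\ge8)$. Degree bounds for very general pairs are in [Ch, ATY]. Corollary 3 needs no genericity and reaches the optimal degree.

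Alpöge has announced a proof of Vojta's conjecture in Diophantine geometry, as reported in arXiv:2612.13015. I have not seen that work and do not use it.

### The method

The method has a parallel in [CZ1]. The logarithmic differential of a unit on a curve has at most $2g-2+\#S$ zeros. When the degree is large, this is a negligible cost, and it forces an abnormal coincidence. In [CZ1] the coincidence is a large greatest common divisor, which a separate estimate excludes. That estimate needs two units.

We have only one logarithmic form, pulled back from $B$. The scarcity of its zeros says that the curve is almost unramified over $B$. So it consists mostly of sections of $\pi$ over large flat discs. The proximity of two sections takes the place of the greatest common divisor. We bound it in §4 by potential theory instead of Wronskians, and conclude that only finitely many limit sections exist. The curve must therefore stay abnormally close to a fixed algebraic curve. In §6 we turn this closeness into negative curvature.

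Three ideas are borrowed. The maximal disc in §4 is modelled on the half-space argument of Boyle–Lind [BL]. Section 5 uses the potential-theoretic Second Main Theorem of Eremenko–Sodin (see [Er]). The function $\rho$ in §6 comes from Ahlfors's proof of Bloch's theorem [Ah].

### Conventions

Let $\bar B$ be the smooth completion of $B$. Let $p:\mathbb C\to B$ be the universal covering, with $p=\exp$ if $B=\mathbb C^*$. We use the coordinate $z$ of $\mathbb C$ locally on $B$, and put $\alpha=dz$. A *section* over an open subset of $\mathbb C$ is a holomorphic map $\sigma$ to $U$ with $\pi\sigma=p$. We write $D(z,r)$ for a Euclidean disc.

Let $B_1$ be the normalization of $B$ in $\mathbb C(U)$. If $B_1\to B$ is unramified, we replace $B$ by $B_1$. Otherwise $B_1$ is hyperbolic, and the Schwarz lemma shows that there is no section over $D(0,R)$ for large $R$. So we may assume:

$$\text{the general fibre of $\pi$ is connected, or there is no section over $D(0,R)$ for large $R$.}\tag{1}$$

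The symbol $\Delta$ is the Euclidean Laplacian in a local coordinate, and conformal metrics are identified with their densities. Poincaré metrics satisfy $\Delta\log\lambda=\lambda^2$. We write $\mathbb H$ for the hyperbolic plane and $\Delta_{\mathbb H}$ for its Laplace–Beltrami operator. Standard facts on hyperbolic spaces are in [Ko].

## 2. A model and a distance function

**Proposition 4.** There are a finite set $\Sigma\subset B$ and a point $b\in\Sigma$ with the following data, where $B^\circ=B\setminus\Sigma$ and $U^\circ=\pi^{-1}(B^\circ)$:

- a finite map $B'\to\bar B$ of smooth projective curves, unramified over $B^\circ$;
- a stable curve $\pi':Y\to B'$ of genus $\ge2$, smooth over $B^\circ$, with induced map $\kappa:Y\to\bar B$ and $Y^\circ=\kappa^{-1}(B^\circ)$;
- a Zariski open set $U'\subset Y^\circ$ and a finite étale map $\gamma:U'\to U^\circ$ over $B^\circ$, of degree $N$;
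- a function $u:Y^\circ\times_{B'}Y^\circ\to[-\infty,0]$.

Fix Fubini–Study metrics on $Y$ and $\bar B$. These data satisfy:

**(i)** $u$ is quasi-plurisubharmonic, and $dd^cu$ is bounded below by a negative constant times the product Fubini–Study form.

**(ii)** $u(y,y')=\log\operatorname{dist}(y,y')+a_0\log\operatorname{dist}(\kappa(y),b)+O(1)$ for some $a_0\ge0$.

**(iii)** Near the diagonal, in local fibre coordinates, $u=\log|y-y'|+\phi(z,y,y')$, where $\phi$ is smooth and $\phi(z,y,y)$ is plurisubharmonic.

**(iv)** If the general fibre of $\pi$ is connected, there is $a>0$ with the following property. Let $D$ be a small disc centred at $b$. Lift the sections over $D$ to maps from the universal cover of $D\setminus\{b\}$ to $U'$. Let $\mathcal A$ be the closure of this set of lifts under locally uniform convergence in $Y^\circ$. If $s_n,s_n'\in\mathcal A$ have the same limit and $\pi's_n=\pi's_n'$, then for large $n$
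$$u(s_n,s_n')\le a\log|z-b|+O_n(1).$$

All of this remains true when $\Sigma$ is enlarged.

In the second case of (1), property (iv) will never be used, and we put $a=1$.

*Proof.* The components of a general fibre of $\pi$ are hyperbolic, since $U$ is of log general type. Their fundamental groups are residually finite. So there is a finite Galois extension of $\mathbb C(U)$ that is étale over the generic fibre and has ramification index $\ge4$ at each puncture. By Riemann–Hurwitz, the covering fibres have genus $\ge2$.

Compose this extension with a suitable Galois extension of $\mathbb C(B)$. By stable reduction we obtain the function field of a stable curve $Y\to B'$, which is a product if it is isotrivial. For large $\Sigma$ this gives the first three data.

Let $\omega=\omega_{Y/B'}$. The image of $\Omega_{Y/B'}\to\omega$ is $\mathcal I\omega$, where $\mathcal I$ is the product over the nodes $\nu$ of ideals $\mathcal I_\nu$. If $Y$ is given by $xy=t^n$ at $\nu$, then $\mathcal I_\nu=(x,y)$. We shall arrange that for some $m\geq 1$,
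$$\mathcal I^m\omega^m\otimes\mathcal L\ \text{ is globally generated},\tag{2}$$
where $\mathcal L=\mathcal O$ in the product case and $\mathcal L=\mathcal O(-\kappa^*b)$ otherwise. In the product case, $m=1$ works.

*Obtaining (2) in the non-isotrivial case.* Take any $b\in\Sigma$. By Arakelov's theorem [Ar], $\omega$ is ample. Let $r$ be the number of nodes, and choose $m_0$ so that every $\mathcal I_\nu\omega^{m_0}$ is globally generated.

A closed surface has finitely many types of essential simple closed curves. So the fundamental group of a fibre has a characteristic finite quotient in which all these curves have order $\ge2m_0r$. After a base change, the corresponding étale cover of the generic fibre extends to an admissible cover [ACV]. This is a stable curve $Y_1$ with a finite map to $Y$ such that $\omega$ pulls back to its dualizing sheaf $\omega_1$. Its nodes are the points over the nodes of $Y$. Over $\nu$ the map is $(x,y)=(x_1^{e_\nu},y_1^{e_\nu})$, where $e_\nu\ge2m_0r$ is the order of the vanishing cycle.

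We have $(x_1,y_1)^j=(x_1^e,y_1^e)(x_1,y_1)^{j-e}$ for $j\ge2e$. Put $l_\nu=\lfloor m/e_\nu\rfloor-1$. Then the sheaf (2) for $Y_1$ is a quotient of the tensor product of the pullbacks of the $(\mathcal I_\nu\omega^{m_0})^{\otimes l_\nu}$ with $\mathcal R\,\omega_1^{m'}\otimes\mathcal L$. Here $m'=m-m_0\sum l_\nu\ge m/2$, and $\mathcal R$ belongs to a finite list of ideals independent of $m$. Since $\omega_1$ is ample, (2) holds on $Y_1$ for large $m$. Replace $Y$ by $Y_1$ and enlarge $\Sigma$.

*Construction of $u$.* Let $\mathcal J$ be the ideal of the diagonal in $Y\times_{B'}Y$. The map $\mathrm{Sym}^m\Omega_{Y/B'}\to\mathcal J^m/\mathcal J^{m+1}$ is onto with torsion kernel. So there is a surjection $\mathcal J^m\to\mathcal I^m\omega^m$. Over $Y^\circ$ it takes the leading Taylor coefficient. Let $\mathcal K$ be its kernel.

Choose generators $\eta_j$ of (2). Choose a sufficiently ample bundle $\mathcal M=\mathcal O(l,l)$ on $Y\times_{B'}Y$, with generators $\mu_i$. By Serre vanishing, the products $\eta_j\mu_i$ lift to sections of $\mathcal J^m\otimes\mathcal L\otimes\mathcal M$. Add generators of $\mathcal K\otimes\mathcal L\otimes\mathcal M$. The resulting sections $\tau_h$ generate $\mathcal J^m\otimes\mathcal L\otimes\mathcal M\subset\mathcal M$. Put
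$$u=\frac1{2m}\log\frac{\sum|\tau_h|^2}{\sum|\mu_i|^2}-\text{const}.$$

Then (i) is clear, and (ii) holds with $a_0=0$ in the product case and $a_0=1/m$ otherwise. In (iii), $\phi(z,y,y)=\frac1{2m}\log\sum|\eta_j/dy^m|^2-\text{const}$, which is plurisubharmonic. In the non-isotrivial case, (iv) follows from (ii).

*Proof of (iv) in the product case $Y=B'\times F$.* We must still choose $b$. The Galois group $G$ of $\gamma$ acts diagonally, because $\operatorname{Aut}F$ is finite. Since the general fibre of $\pi$ is connected, $B'/G=\bar B$. Put $G_1=\ker(G\to\operatorname{Aut}F)$.

Let $E\subset F$ be a finite set containing the fixed points of all nontrivial automorphisms of $F$, and the projections of the indeterminacy points of $\gamma:Y\dashrightarrow X$. The punctures of the fibres have nontrivial inertia. So, for large $\Sigma$, we have $Y^\circ\setminus U'\subset B'\times E$.

Let $b\in\Sigma$ and write $z-b=\zeta^N$. A lift $s$ of a section near $b$ is a single-valued function of $\zeta$. It extends to $\zeta=0$, since $F$ is compact hyperbolic. We claim that for some $b\in\Sigma$, every such lift has $s(0)\in B'\times E$.

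Suppose that a lift at $b$ has $s(0)=(b',y)$ with $y\notin E$. Its monodromy $g\in G$ fixes $(b',y)$, so $g\in G_1$. Hence the Galois cover $B'/G_1\to\bar B$ has a local section at $b$, and is unramified over $b$. Also $\gamma(b',y)\in U$. So $\gamma$ sends the general point of $\{b'\}\times F$ into $U$, and by $G$-invariance the same holds for every $b'$ over $b$.

If this happened for every $b\in\Sigma$, then $\gamma$ would induce a dominant morphism $B_2\times F_0\to U$, with $B_2\to B$ finite étale and $F_0\subset F$ Zariski open. This is impossible, as $B_2\times F_0$ has log Kodaira dimension $1$. The claim follows.

Choose $b$ as in the claim. By Montel's theorem, every $s\in\mathcal A$ extends to $\zeta=0$ with $s(0)\in B'\times E$, and $s(0)$ depends continuously on $s$. So in (iv) we have $s_n(0)=s_n'(0)$ for large $n$, and we may take $a=1/N$. ∎

**Lemma 5.** The holomorphic maps $\mathbb H\to Y^\circ$ are uniformly Lipschitz as maps to $Y$.

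*Proof.* Otherwise Brody's lemma gives a nonconstant $h:\mathbb C\to Y$ that is a limit of maps from expanding discs to $Y^\circ$. Since $B^\circ$ is hyperbolic, $h$ lies in a fibre. If $h$ passed through a node $xy=t^n$, Hurwitz's theorem would make both $x\circ h$ and $y\circ h$ vanish identically. So $h$ lies in a component of a stable curve with its nodes removed. Such a curve is hyperbolic, a contradiction. ∎

Thus $Y^\circ$ is hyperbolically embedded in $Y$. By the Kwack–Kobayashi extension theorem, every holomorphic map from a punctured disc to $Y^\circ$ extends to a map into $Y$.

## 3. Proximity

Fix a smooth radial kernel $k\ge0$ on $\mathbb H$ of mass one, supported within radius $1$ and positive within radius $1/2$. Convolution with $k$ commutes with isometries and with $\Delta_{\mathbb H}$, and it fixes harmonic functions.

If $v\le0$ and $\Delta_{\mathbb H}v\ge-C_0$, the circular means of $v$ increase with the radius, up to a bounded error for bounded radii. Hence
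$$|k*v(x)|\le|v(x)|+C,\qquad |\nabla(k*v)(x)|\le C\int_{\operatorname{dist}(x,\cdot)<1}|v|\le C'(1+|k*v(x)|).\tag{3}$$

We also use the following observation. Suppose $\mathbb H$ covers a surface having a cusp with local coordinate $z-b$. On a component of the preimage of a punctured disc about the cusp, for $v\le0$,
$$v\le a\log|z-b|+O(1)\quad\Longrightarrow\quad k*v\le a\log|z-b|+O(1).\tag{4}$$
Indeed, $\log|z-b|$ is harmonic, and unit balls centred deep in the cusp stay in that component.

A *pair* consists of distinct holomorphic maps $s,s':\mathbb H\to Y^\circ$ with $\pi's=\pi's'$. By (i) and Lemma 5, $\Delta_{\mathbb H}u(s,s')\ge-C_0$ for a constant $C_0$ independent of the pair. The *proximity* of the pair is
$$P=-k*u(s,s')\ge0 .$$

**Lemma 6.** We have $\Delta_{\mathbb H}P\le C_0$, and $\log(1+P)$ is uniformly Lipschitz. Suppose that pairs $(s_n,s'_n)$ converge locally uniformly to maps $s,s':\mathbb H\to Y^\circ$.

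- If $s\ne s'$, their proximities are locally uniformly bounded.
- If $s=s'$, their proximities tend to $\infty$ and satisfy $\Delta_{\mathbb H}P\le o(1)$, both locally uniformly.

*Proof.* Everything except the last inequality follows from (3) and (ii). For that inequality use (iii). The term $\log|y-y'|$ pulls back to a subharmonic function. The Laplacian of the pullback of $\phi$ converges to that of the pullback of $\phi(z,y,y)$ by $s$, which is nonnegative. ∎

Let $\lambda_B$ be the Poincaré metric of $B^\circ$, and put $\theta=\pi a/(2\operatorname{Area}B^\circ)$. Fix a small disc $D$ about $b$, of diameter $<1$, whose closure meets $\Sigma$ only at $b$.

**Lemma 7.** For every $C_1>0$ there are a compact set $K\subset B^\circ$ and a smooth function $\psi$ on $B^\circ$ such that:

- $K$ is the complement in $\bar B$ of small disjoint round discs about the points of $\bar B\setminus B^\circ$, and it contains $\bar D\setminus\frac12D$;
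- $\Delta\psi\le-\theta\lambda_B^2$ everywhere, and $\Delta\psi\le-(C_1+\theta)\lambda_B^2$ outside $K$;
- $\psi$ is bounded below outside $D$, and $\psi-\frac a2\log|z-b|$ is bounded below on $D$.

*Proof.* Choose $K$ with $C_1\operatorname{Area}(B^\circ\setminus K)<\pi a/2$. There is then a smooth function $h\ge\theta$ with $h\ge C_1+\theta$ outside $K$ and $\int h\lambda_B^2=\pi a$. Solve $\Delta\psi=\pi a\,\delta_b-h\lambda_B^2$ on $\bar B$. The lower bounds hold because superharmonic functions are locally bounded below. ∎

## 4. There are finitely many limit sections

Put $\Omega=p^{-1}(B^\circ)$, and let $\varpi:\mathbb H\to\Omega$ be the universal covering. Let $\Gamma_0\subset\Gamma$ be the deck groups of $\varpi$ and $p\varpi$. Let $\mathbb H_R$ be the component of $\varpi^{-1}(D(0,R))$ containing a fixed base point. These domains are simply connected and exhaust $\mathbb H$.

A section $\sigma$ over $D(0,R)$ gives $N$ lifts $\mathbb H_R\to U'$ of $\sigma\varpi$. Let $\mathcal S$ be the set of maps $\mathbb H\to Y^\circ$ that are locally uniform limits of such lifts with $R\to\infty$.

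The set $\mathcal S$ is $\Gamma$-invariant, and it is compact by Lemma 5. Each $\Gamma_0$-orbit has at most $N$ elements, because deck transformations permute the $N$ lifts of a section. In the second case of (1), $\mathcal S$ is empty.

**Theorem 8.** The set $\mathcal S$ is finite.

*Proof.* Take $K$ and $\psi$ from Lemma 7 with $C_1=C_0$, and put $\tilde K=p^{-1}(K)$. We shall bound $P$ over $K$, uniformly for all pairs in $\mathcal S$. This suffices. Indeed, if $s_n\to s$ in $\mathcal S$ with $s_n\neq s$, then $\pi's_n=\pi's$ for large $n$, and the proximity of $(s_n,s)$ tends to infinity.

*Step 1: large proximity.* There is a constant $L$ such that, for every pair in $\mathcal S$ and every $x$ over $K$ with $P(x)>L$:

- $\Delta_{\mathbb H}P(x)\le\theta$;
- if $x$ lies over $D$, then $P\ge-a\log|z-b|-O(1)$ on the component over $D\setminus\{b\}$ containing $x$.

To see this, take a sequence of counterexamples with $P(x)\to\infty$. Use $\Gamma$ to keep $x$ in a compact set, and pass to a convergent subsequence. By Lemma 6 the two limit maps coincide. Then Lemma 6, (iv) and (4) give a contradiction.

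*Step 2: choosing sheets.* For each pair, $P$ descends to an unramified cover $T\to\Omega$ of degree at most $N^2$. Let $P_1(z)\ge P_2(z)\ge\cdots$ be its values over $z$, followed by zeros. By Lemma 6 and periodicity,
$$1+P_j(z)\le C(r)\,(1+P_j(z'))\qquad(z,z'\in\tilde K,\ |z-z'|\le r).\tag{5}$$

Suppose the desired bound fails. Let $n$ be the largest index for which $P_n$ is unbounded on $\tilde K$ as the pair varies. Increase $L$ so that $P_{n+1}<L$ on $\tilde K$ for all pairs.

Choose a pair and a point $z_0\in\tilde K$ with $P_n(z_0)$ very large. Let $r\le\infty$ be maximal such that $P_n>L$ on $\tilde K\cap D(z_0,r)$. By (5), we can make $r$ arbitrarily large.

Over $\tilde K\cap D(z_0,r)$, the points where $P>L$ form an $n$-sheeted subcover of $T$. The components of $\Omega\setminus\tilde K$ are punctured discs of diameter $<1$, together with two half-planes if $B=\mathbb C^*$. The subcover extends over each punctured disc whose boundary lies in $D(z_0,r)$. It also extends over the part of each half-plane in $D(z_0,r)$, which is simply connected and attached along a segment. We obtain a subcover $T'$ over $\Omega\cap D(z_0,r-1)$. Fill in its punctures.

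*Step 3: a lower bound.* By Step 1 and Lemma 7, $P+\psi$ is superharmonic on $T'$ away from the punctures. Over $D(z_0,r-2)$ it is bounded below near each puncture, so it extends superharmonically. Near a puncture over $\tilde b\in p^{-1}(b)$ it is at least $-\frac a2\log|z-\tilde b|-O(1)$.

Outside the preimage of $D$ we have $P+\psi\ge-C$, with $C$ independent of the pair. By the minimum principle, this bound holds everywhere over $D(z_0,r-3)$. Let $r'\le r-4$ be finite, and let $\mathcal G$ be the Green function of $D(z_0,r')$. A second use of the minimum principle gives
$$P_n(z)\ge\frac a2\sum_{\tilde b\in p^{-1}(b)\cap D(z_0,r')}\mathcal G(z,\tilde b)-C'\qquad(z\in\tilde K\cap D(z_0,r')).\tag{6}$$
Here $C'$ is also independent of the pair. At $z=z_0$ the sum tends to infinity with $r'$. So $r$ is finite, and we take $r'=r-4$.

*Step 4: the edge of the disc.* By maximality of $r$, there is $z_1\in\tilde K$ with $|z_1-z_0|=r$ and $P_n(z_1)\le L$. Fix $d$ such that every point of the convex hull of $\tilde K$ is within distance $d$ of both $\tilde K$ and $p^{-1}(b)$. Choose $z_2\in\tilde K$ with $|z_2-z_0|\le r'-1$ and $|z_2-z_1|\le5+2d$. By (5), $P_n(z_2)$ is bounded independently of the pair.

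For $1\le j\le|z_2-z_0|/(3d)$, take the point of the segment $[z_2,z_0]$ at distance $3dj$ from $z_2$. Choose $b_j\in p^{-1}(b)$ within distance $d$ of it. The $b_j$ are distinct, with $|b_j-z_2|\le4dj$ and $r'-|b_j-z_0|\ge2dj$. The formula for the Green function of a disc gives
$$\mathcal G(z_2,b_j)\ge\frac12\log\Big(1+\frac{(r'-|z_2-z_0|)(r'-|b_j-z_0|)}{|z_2-b_j|^2}\Big)\ge\frac12\log\Big(1+\frac1{8dj}\Big).$$
By (6), $P_n(z_2)\ge c\log r-C$ with $c>0$. For large $r$ this is a contradiction. ∎

Each $s\in\mathcal S$ is now invariant under a subgroup of finite index in $\Gamma$. So it is defined on a finite cover of $B^\circ$ and extends across the cusps. Its image therefore lies in an algebraic curve.

Choose a nonempty algebraic curve $Z'\subset Y$, without vertical components, containing all these images. Enlarge $\Sigma$ so that $Z'\cap Y^\circ$ is étale over $B'$, of degree $\ell$ say. The elements of the new set $\mathcal S$ still map into $Z'$, because the lifts defining them continue to the old domains and subconverge there. From now on, $B^\circ$, $\theta$ and $D$ refer to the enlarged $\Sigma$. The exceptional set of Theorem 1 is
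$$Z=\pi^{-1}(\Sigma)\cup\gamma(Z'\cap U').$$

## 5. A lemma on minima

We need the proximity of a curve to the nearest branch of $Z'$. This involves a minimum of almost subharmonic functions, and the branches may collide over the cusps.

Eremenko, Fuglede and Sodin proved the following ([EFS]; see [Er, Theorem 8]). *If finitely many subharmonic functions on a plane domain have subharmonic pairwise minima, then their minimum is subharmonic.*

Suppose $v_0,v_1,v_2$ are subharmonic and their three pairwise maxima equal the same function $v$. The functions $v_i+v$ have pairwise minima $v_i+v_j$, so the theorem applies to them. It gives
$$\Delta(v_0+v_1+v_2-v)\ge0.\tag{7}$$

Let $\mathbb B_r$ be the ball of radius $r$ about a point $o\in\mathbb H$.

**Lemma 9.** Given $\ell$, $C$ and $\delta>0$, there is $C'$ with the following property. Let $u_1,\dots,u_\ell$ be quasi-subharmonic on $\mathbb B_4$ with $\Delta_{\mathbb H}u_j\ge-C$. Let $h$ be harmonic on $\mathbb B_4$. Let $c_{ij}=c_{ji}$ be real numbers with $c_{il}\ge\min(c_{ij},c_{jl})$ for distinct indices. Suppose that for $i\ne j$ the three pairwise maxima of $u_i,\ u_j,\ -c_{ij}h$ differ by at most $C$. Put
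$$A=\sum_{i\le j}\int_{\mathbb B_3}\big(\Delta_{\mathbb H}\max(u_i,u_j)+C\big).$$
Then $\Delta_{\mathbb H}(k*\min_ju_j)(o)\ge-C'-\delta A$.

*Proof.* Write $\approx$ for equality up to an error bounded in terms of $\ell$ and $C$. Put $u_I=\min_{i\in I}u_i$.

If $\#I\ge2$, let $c$ be the least $c_{ij}$ on $I$. The relation "$i=j$ or $c_{ij}>c$" is an equivalence relation with at least two classes. So we can split $I=I_1\sqcup I_2$ into nonempty parts with $c_{ij}=c$ for all $i\in I_1$, $j\in I_2$. Put $W=\max(u_i,u_j)$ for one such $i,j$.

By hypothesis, every other such maximum is $\approx W$, and so is $\max(u_l,-ch)$ for every $l\in I$. Taking minima, we find that the three pairwise maxima of $u_{I_1},u_{I_2},-ch$ are all $\approx W$. In particular
$$u_I\approx u_{I_1}+u_{I_2}-W.\tag{8}$$
By induction, $u_I$ is $\approx$ a linear combination of the functions $\max(u_i,u_j)$, $i\le j$, with bounded coefficients. Hence $|\Delta_{\mathbb H}(k*u_I)(o)|=O(1+A)$.

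If the lemma fails, there is therefore a sequence of data with $A\to\infty$ and $\Delta_{\mathbb H}(k*\min u_j)(o)\le-\delta A$. Pass to a subsequence on which the splittings are fixed, and $\Delta u_I/A\to\nu_I$ and $\Delta W/A\to\mu$ as distributions on $\mathbb B_3$. It suffices to prove $\nu_I\ge0$ for every $I$. This is clear for singletons. By (8), $\nu_I=\nu_{I_1}+\nu_{I_2}-\mu$, and by induction $\nu_{I_1},\nu_{I_2}\ge0$.

Consider
$$F_0=(W+ch)/A,\qquad F_1=(W-u_{I_1})/A,\qquad F_2=(W-u_{I_2})/A .$$
The minimum of any two of these tends uniformly to $0$. Up to a uniform $o(1)$, each is a harmonic function plus the Green potential of a signed measure of bounded mass on $\mathbb B_3$. These potentials are precompact in $L^1$. The negative parts of the harmonic terms are thus bounded in $L^1$, and hence locally bounded. By Harnack's theorem, along a subsequence each $F_i$ either converges in $L^1_{\rm loc}$ or tends to $+\infty$ locally in measure.

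If some $F_i$ tends to $+\infty$, the other two tend to $0$. Then $\mu=\nu_{I_1}$ or $\mu=\nu_{I_2}$, so $\nu_I\ge0$.

Otherwise put $v_i=\lim(F_0-F_i)$. Then $v_0=0$, and $\Delta v_i=\nu_{I_i}\ge0$ for $i=1,2$. The pairwise maxima of the subharmonic functions $v_i$ all equal $v=\lim F_0$, and $\Delta v=\mu$. So (7) gives $\nu_I\ge0$. ∎

## 6. A negatively curved metric on every curve

Let $M$ be a connected Riemann surface and $f:M\to U$ a holomorphic map. Assume that $f(M)\not\subset Z$ and that $t=\pi f$ is nonconstant. Put $M^*=t^{-1}(B^\circ)$, and call the points of $M\setminus M^*$ *punctures*. Let $\lambda$ be the Poincaré metric of $M^*$.

**Proposition 10.** There is a conformal pseudometric $e^\Phi$ on $M$, with $\Phi$ locally subharmonic, such that on $M^*$
$$\Delta\Phi\ge c\lambda^2,\qquad e^\Phi\le C\lambda,\qquad e^\Phi\ge c_Q\lambda\ \text{ on }f^{-1}(Q),$$
for every compact $Q\subset U\setminus Z$. The positive constants $c,C,c_Q$ do not depend on $M$ or $f$.

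The proof occupies this section. All constants are independent of $(M,f)$, except for $O(1)$ terms describing behaviour near an individual point of $M$.

Write $|\alpha|$ for $|t^*\alpha|$, and put
$$\lambda_0=t^*\lambda_B,\qquad w=\log(\lambda/\lambda_0)\ge0 .$$
Away from the critical points of $t$ we have $\Delta w=\lambda^2-\lambda_0^2$. The function $w$ is bounded near each puncture, since both metrics have the same cusp asymptotics there.

Let $\rho(x)\in[0,\infty]$ be the supremum of the radii $r$ for which there is a holomorphic map $\varphi:D(z,r)\to M$ with $\varphi(z)=x$ and $t\varphi=p$. Note that $f\varphi$ is then a section.

### 6.1. Proximity to $Z$

On the universal cover $\mathbb H$ of $M^*$, the map $f$ has $N$ lifts $\tilde f$ to $U'$. For each of them, let $g_1,\dots,g_\ell$ be the lifts of $\pi'\tilde f$ to $Z'$, and put $u_j=u(\tilde f,g_j)$.

Fix a smooth, compactly supported radial kernel $k'\ge0$ with $k'\ge1$ within radius $3$. Choose $\delta>0$ with $\delta\ell^2C_0\int k'\le\theta/4$. Define
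$$V=\frac1N\sum_{\tilde f}\Big(-k*\min_ju_j-\delta\sum_{i\le j}k'*\max(u_i,u_j)\Big).$$
This smooth function is nonnegative and descends to $M^*$. By (3) and its analogue for $k'$, it is uniformly bounded on $f^{-1}(Q)$. The terms containing $\delta$ contribute at most $\theta/4$ to $\Delta_{\mathbb H}V$.

We check the hypotheses of Lemma 9 at any point $o$. By (ii) and the triangle inequality, the three pairwise maxima of $u(y,y')$, $u(y',y'')$, $u(y,y'')$ differ by a bounded amount. The map $t$ decreases hyperbolic distances. So the image of $\mathbb B_4$ lies either in a fixed compact subset of $B^\circ$ or in a fixed small disc about a cusp.

In the first case $u(g_i,g_j)=O(1)$, and we take $h=0$ and $c_{ij}=0$. In the second case let $\xi$ be a local coordinate at the cusp, and put $h=-\log|\xi\circ t|$. The Puiseux expansions of the branches of $Z'$ give $u(g_i,g_j)=-c_{ij}h+O(1)$, with $c_{il}\ge\min(c_{ij},c_{jl})$.

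So Lemma 9 applies. Since $k'\ge1$ on $\mathbb B_3$, the terms of $V$ containing $\delta$ cancel the error $\delta A$, up to a constant. Thus
$$\Delta V\le C_1\lambda^2\tag{9}$$
for a constant $C_1$. Now take $K$ and $\psi$ from Lemma 7 for this $C_1$.

**Lemma 11.** There is $R\ge2$ with the following property. Call $x$ *good* if $t(x)\in K$ and $\rho(x)\ge R$. At a good point, $\Delta V\le\frac\theta2\lambda^2$. If moreover $t(x)\in D$, the component of $t^{-1}(D)$ containing $x$ maps isomorphically onto $D$, and on it $V\ge-a\log|z-b|-O(1)$.

*Proof.* The inverse branch $\varphi$ shows that the component maps isomorphically onto $D$. For the other assertions, consider a sequence $(M_n,f_n,x_n)$ with $t_n(x_n)\in K$ and $\rho(x_n)\to\infty$. It suffices to prove them along a subsequence.

Uniformize $M_n^*$ so that $o\mapsto x_n$. Lift $t_n$ through $p\varpi$ to a map $\hat t_n:\mathbb H\to\mathbb H$, with $\hat t_n(o)$ in a fixed compact set. The inverse branches lift to right inverses $\hat\varphi_n$ of $\hat t_n$. They send $\hat t_n(o)$ to $o$, and their domains exhaust $\mathbb H$. Along a subsequence we get limits with $\hat t\hat\varphi=\mathrm{id}$. By the Schwarz lemma, $\hat t$ and $\hat\varphi$ are automorphisms.

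For each of the $N$ lifts we may assume $\tilde f_n\to\tilde f$. The maps $s_n=\tilde f_n\hat\varphi_n$ are lifts of sections over expanding discs. So $s=\tilde f\hat\varphi$ belongs to $\mathcal S$ and maps into $Z'$. For large $n$ we have $\pi's_n=\pi's$, and we may number the branches so that $g_{1,n}\hat\varphi_n=s$.

Then $g_{1,n}\to\tilde f$, while the other branches converge to maps that nowhere meet $\tilde f$. So $\min_ju_j=u_1$ on $\mathbb B_2$ for large $n$. Lemma 6 now gives $\Delta_{\mathbb H}V(o)\le o(1)+\theta/4$.

If $t_n(x_n)\in D$, apply (iv) to the sequence $s_n$ and the constant sequence $s$. It gives $u_1\le a\log|z-b|+O_n(1)$ over the component in question. Then (4) gives the bound on $V$. ∎

Let $\psi_1$ be $\frac a2\log|z-b|$ multiplied by a smooth cutoff that is compactly supported in $D$ and equal to $1$ on $\frac12D$. Define $\Psi=(\psi-\psi_1)\circ t$ on the components of $t^{-1}(D)$ that contain no good point, and $\Psi=\psi\circ t$ elsewhere. Then $\Psi$ is smooth on $M^*$. By Lemmas 7 and 11, $V+\Psi$ is bounded below near every puncture.

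By (9) and the same lemmas, $\Delta(V+\Psi)$ is at most:

- $C_1\lambda^2-(C_1+\theta)\lambda_0^2$ where $t\notin K$;
- $\frac\theta2\lambda^2-\theta\lambda_0^2$ at good points;
- $C\lambda^2$ at the remaining points, where $\rho<R$ and $\lambda_0\le C|\alpha|$.

Hence there is a constant $C_2$ such that $\Delta(V+\Psi)\le C_2\lambda^2$ and
$$\Delta(V+\Psi)\le-\tfrac\theta2\lambda^2+C_2\big(\lambda^2-\lambda_0^2+\mathbf 1_{\rho<R}|\alpha|^2\big).\tag{10}$$

### 6.2. Paying for the error with the zeros of $\alpha$

Put
$$\beta(r)=\tfrac14\log\frac Rr+\frac{r^2-R^2}{8R^2}\quad(r\le R),\qquad\beta(r)=0\quad(r\ge R).$$
This function is nonnegative and nonincreasing. Away from the critical points of $t$, $\beta(\rho)$ is continuous, since $\min(\rho,R)$ is locally Lipschitz.

Suppose $0<\rho(x_0)<R$. The maximal inverse branch at $x_0$ has a boundary point $z_*$ across which it does not extend. So $\rho\le|z-z_*|$ near $x_0$, with equality at $x_0$. Thus $\beta(|z-z_*|)$ touches $\beta(\rho)$ from below at $x_0$. If $\rho(x_0)\ge R$, the zero function does so. In the sense of smooth functions touching from below,
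$$\Delta\beta(\rho)\ge\mathbf 1_{\rho<R}\,|\alpha|^2/(2R^2).\tag{11}$$

Choose $\varepsilon>0$ with $\varepsilon a\le1$ and $\varepsilon C_2\le1/(2R^2)$. Note that $1/(2R^2)\le 1/4$. Put $2c=\min(\varepsilon\theta/2,\,1/4)$.

If $B$ is elliptic, put $\chi=0$. If $B=\mathbb C^*$, put $x=\operatorname{Re}z$ and $\chi=\log(T_0+\sqrt{1+x^2})$. Then $\Delta\chi\le T_0^{-1}(1+x^2)^{-3/2}$, while $\lambda_B^2\ge c'(1+x^2)^{-1}$ in the coordinate $z$. So we can fix $T_0$ with $\Delta\chi\le c\lambda_B^2$.

Define
$$\Xi=\max\big(\tfrac14w+\beta(\rho),\ w-1\big),\qquad\Phi=\log|\alpha|+\Xi-\varepsilon(V+\Psi)-\chi\circ t .$$

*Curvature.* Consider a noncritical point of $M^*$. If the first entry of $\Xi$ is the maximum there, (10) and (11) give a smooth function touching $\Phi$ from below with Laplacian $\ge c\lambda^2$ at the point. If the second entry is the maximum, then $w\ge4/3$. So $\Delta w\ge\lambda^2/2$, while $\varepsilon\Delta(V+\Psi)\le\lambda^2/4$, and we reach the same conclusion. Since $\Phi$ is continuous on this set, $\Delta\Phi\ge c\lambda^2$ holds there in the sense of distributions.

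*Critical points.* Suppose $t$ has local degree $e\ge2$ at a point of $M^*$ with local coordinate $\zeta$. Then $\rho\asymp|\zeta|^e$ and $w=-(e-1)\log|\zeta|+O(1)$. Since $e-1>(2e-1)/4$, we have $\Xi=w-1$ near the point. So $\Phi$ is smooth there, and the inequality persists.

*Punctures.* Near a puncture, $w$ is bounded and $V+\Psi$ is bounded below. The function $\log|\alpha|+\beta(\rho)$ is bounded if $t$ has local degree $1$. For local degree $e\ge2$ it equals $(e-1-e/4)\log|\zeta|+O(1)$. So $\Phi$ is bounded above, and it extends subharmonically.

*Lower bound.* Let $m_B=|dz|/\lambda_B$, a positive function on $B^\circ$. Since $\Xi\ge w-1$,
$$e^\Phi\ge m_B\,\lambda\,e^{-1-\varepsilon(V+\Psi)-\chi}.$$
This is at least $c_Q\lambda$ on $f^{-1}(Q)$.

*Upper bound.* Let $d$ be the flat distance from the value of $t$ to $\Sigma$. The lift of $t$ to universal covers has hyperbolic derivative $e^{-w}$. By Landau's theorem, a self-map of $\mathbb D$ fixing $0$ with derivative of modulus $e^{-w}$ has an inverse branch on the disc of radius $e^{-2w}/4$. Applying the Schwarz lemma to a lift of the flat disc of radius $d$, we get $\rho\ge de^{-2w}/4$.

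Hence $\Xi\le w+\frac14\log^+(1/d)+C$. Also $-\varepsilon(V+\Psi)\le\frac12\log^+(1/d)+C$. Therefore
$$e^\Phi\le C\lambda\,m_B\max(1,d^{-3/4})\,e^{-\chi}.$$
Near $\Sigma$ we have $m_B\asymp d\log(1/d)$. At the two ends of $\mathbb C^*$ we have $m_B\asymp|\operatorname{Re}z|\asymp e^{\chi}$. So $e^\Phi\le C\lambda$. This proves Proposition 10. ∎

## 7. Proofs of the main results

Proposition 10 gives $\Delta\Phi\ge c'e^{2\Phi}$ on $M$ in the sense of distributions, with $c'>0$ uniform. By the Ahlfors–Schwarz lemma, $M$ is hyperbolic, and its Poincaré metric $\lambda_M$ satisfies
$$e^\Phi\le C\lambda_M.\tag{12}$$
If instead $t$ is constant, $f$ is nonconstant and $f(M)\not\subset Z$, then $f$ maps into a hyperbolic fibre. In that case $M^*=M$ and $\lambda=\lambda_M$.

**Proof of Theorem 1(a).** Take $M=\mathbb D$ with $f(0)\in Q$. Lemma 5, applied to a lift of $f$, gives $\|f'(0)\|\le C_Q\lambda(0)$. Proposition 10 and (12) bound $\lambda(0)$. By rescaling, an entire curve has zero derivative wherever it lies outside $Z$. So it is constant or contained in $Z$.

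**Proof of (b).** Take $M=\mathcal C\setminus S$. We claim that
$$\int_{M^*}\lambda^2\le C\,(2g(\mathcal C)-2+\#S).$$
If $t$ is constant, this is Gauss–Bonnet. Otherwise (12) shows that $\Phi+\log|\zeta|$ extends subharmonically across each point $\zeta=0$ of $S$. So $\Phi$ defines a singular metric on $K_{\mathcal C}(S)$ with nonnegative curvature. Its total mass is $2\pi(2g(\mathcal C)-2+\#S)$, and the claim follows from $\Delta\Phi\ge c\lambda^2$.

On a connected unramified cover of $M^*$ of degree $n\le N$, the map $f$ lifts to $\tilde f$ with values in $U'$. Lemma 5 gives $\deg\tilde f^*\mathcal O_Y(1)\le Cn\int_{M^*}\lambda^2$. Locally on $U'$, the map $\gamma$ is given by homogeneous polynomials of bounded degree. So $n\deg f^*\mathcal O_X(1)\le C\deg\tilde f^*\mathcal O_Y(1)$, and (b) follows.

**Proof of (c).** Take $M=\mathbb D\setminus\{0\}$. If $t$ is nonconstant, then $\Phi+\log|\zeta|$ extends subharmonically across $0$, so $\int\lambda^2<\infty$ near $0$. Thus $t$ has finite area in $\bar B$ near $0$, and it extends holomorphically. In all cases, $f$ therefore maps a smaller punctured disc into $U^\circ$. After a substitution $\zeta\mapsto\zeta^n$ it lifts to $Y^\circ$, and the lift extends to $Y$. Hence $f$ extends to $X$. ∎

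**Proof of Corollary 2.** Entire curves lift to finite étale covers, and these covers are of log general type. So we may assume $b_1(U)>0$. Then the quasi-Albanese map is nonconstant. If its image is a surface, apply the theorem of [CDY] quoted in §1.

Otherwise $U$ dominates a smooth curve other than $\mathbb P^1$ and $\mathbb A^1$. If this curve has genus at most one, it maps nontrivially to $\mathbb C^*$ or to an elliptic curve, and Theorem 1 applies. If it has genus at least two, every entire curve lies in a fibre, and all but finitely many fibres are hyperbolic. ∎

**Proof of Corollary 3.** The complement is of log general type, because the curve has normal crossings and degree at least four. If $F_1=0$ and $F_2=0$ are two components, then $F_1^{\deg F_2}/F_2^{\deg F_1}$ is a nonconstant morphism to $\mathbb C^*$. ∎
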